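\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cT}{{\mathscr T}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cG}{{\mathscr G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}

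\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quantum unique ergodicity in the level aspect]{Quantum unique ergodicity in the level aspect for Laplace eigenfunctions on compact quotients of $\SL_d(\R)/\SO(d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y$ be the compact quotient of $\SL_d(\R)/\SO(d)$ attached to a division algebra of prime degree $d\geq 3$. For almost all squarefree levels $N$, we prove that the mass of \emph{every} Atkin--Lehner invariant Laplace eigenfunction of level $N$ and bounded eigenvalue equidistributes on $Y$. We do not average over the spectrum, and we do not assume that the eigenfunctions are Hecke eigenfunctions. The main tool is a measure rigidity theorem for the family of degeneracy maps.
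\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y_n$ be a sequence of compact locally symmetric spaces converging to their universal cover in the sense of Benjamini and Schramm, and let $a_n$ be uniformly bounded functions on $Y_n$. Quantum Ergodicity in this limit is the statement that
\begin{equation}\label{eq:QE}
\int_{Y_n}a_n|\psi|^2-\int_{Y_n}a_n\longrightarrow 0
\end{equation}
for \emph{most} members $\psi$ of an orthonormal eigenbasis in a fixed spectral window. (Integrals over compact quotients are taken with respect to the uniform probability measure.) Following the work of Anantharaman and Le Masson on regular graphs \cite{AL}, this was established, under natural hypotheses, for hyperbolic surfaces by Le Masson and Sahlsten \cite{LS} and in rank one by Abert, Bergeron and Le Masson \cite{ABL}. Brumley and Matz \cite{BM} treated $\SL_d(\R)/\SO(d)$. Their argument was repaired, and extended to most symmetric spaces, by Brumley, Marshall, Matz and Peterson \cite{BMMP}.

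All of these results bound a variance, and so give no information on an individual eigenfunction. Le Masson and Sahlsten asked when \eqref{eq:QE} holds for \emph{every} eigenfunction \cite[Question 1.3]{LS}, and the question is recalled in \cite[Remark 1.1]{BM}. This is the problem of Quantum Unique Ergodicity in the level aspect. Its basic case is that of coverings $Y_n\to Y$, with $a_n$ pulled back from a fixed function on $Y$. Some condition is then needed, because an eigenfunction may itself be pulled back from $Y$.

For holomorphic newforms on the modular curves, equidistribution was conjectured by Kowalski, Michel and VanderKam \cite{KMV}, and proved by Nelson \cite{Nel11} and Nelson, Pitale and Saha \cite{NPS}; see also \cite{Hu}. These proofs use $L$-functions and Fourier expansions at a cusp. On compact quotients, Nelson \cite{Nel18} treated principal series newvectors whose level is a growing power of a fixed prime. Each of these theorems concerns the group $\GL_2$, and requires the form to be an eigenfunction of Hecke operators away from the level.

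In this paper we prove Quantum Unique Ergodicity in the level aspect in higher rank, for almost all squarefree levels, and for eigenfunctions of the Laplacian alone.

\subsection{The arithmetic setting}
Let $d$ be a prime and let $D$ be a central division algebra of degree $d$ over $\Q$ with $D\otimes\R\simeq M_d(\R)$. Fix a maximal order $\cO$ of $D$, let $\Gamma$ be its group of elements of reduced norm one, and put
\[
S=\SL_d(\R)/\SO(d),\qquad Y=\Gamma\bs S.
\]
The space $Y$ is compact, and it is a manifold when $d\geq 3$. These are the spaces on which Silberman and Venkatesh \cite{SV} proved Arithmetic Quantum Unique Ergodicity in the large frequency regime.

A \emph{level} $N$ will be a squarefree integer at whose prime factors $D$ is split. We write $\omega(N)$ for the number of these factors, and identify $\cO\otimes\Z_p$ with $M_d(\Z_p)$ for $p\mid N$. Let $Y_I(N)\to Y$ be the covering of Iwahori level $N$. A point of $Y_I(N)$ is a point of $Y$ together with, for each $p\mid N$, a chain of lattices
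\begin{equation}\label{eq:chain}
L_0\supset L_1\supset\cdots\supset L_d=pL_0,\qquad [L_j:L_{j+1}]=p,
\end{equation}
in $\Q_p^d$. Retaining only $L_0\supset L_1$ gives the usual covering $Y_0(N)$. Retaining only $L_{v_p}$, for a vector $v=(v_p)\in(\Z/d)^{\omega(N)}$, gives a \emph{degeneracy map}
\[
\pi_v:Y_I(N)\longrightarrow Y.
\]
Thus $\pi_0$ is the standard projection, and the maps with $v\in\{0,1\}^{\omega(N)}$ are the degeneracy maps of $Y_0(N)$.

Shifting the indices in \eqref{eq:chain} defines an isometric action of the Atkin--Lehner group $(\Z/d)^{\omega(N)}$ on $Y_I(N)$. We denote the quotient by $Y^+(N)$. It is the analogue of the quotient of the modular curve $X_0(N)$ by all its Atkin--Lehner involutions.

\subsection{Our main results}
Eigenfunctions are always normalized in $L^2$.

\begin{theorem}\label{thm:main}
Let $d\geq 3$ be prime. There is a set $\cN$ of density one among all levels with the following property. For every $\Lambda>0$ and every $a\in C(Y)$,
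\[
\sup_\psi\bigg|\int_{Y_I(N)}(a\circ\pi_0)|\psi|^2-\int_Ya\bigg|\longrightarrow 0
\]
as $N\to\infty$ in $\cN$. The supremum is over all Laplace eigenfunctions $\psi$ on $Y^+(N)$ of eigenvalue at most $\Lambda$.
\end{theorem}

The function $\psi$ may be any vector in any eigenspace. It need not be new, tempered, or an eigenfunction of any operator other than the Laplacian. We know of no earlier equidistribution theorem in the level aspect, for a deterministic family of compact quotients, which does without Hecke operators in this way.

Theorem \ref{thm:main} follows from a statement in which $\psi$ has no symmetry at all: every eigenfunction equidistributes under almost every degeneracy map.

\begin{theorem}\label{thm:general}
Assume that we are in one of the following cases:
\begin{enumerate}
\item[(i)] $d$ is any prime, $V=\{0,1\}$, and $N\to\infty$ with $\omega(N)/\log\log N\to\infty$;
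\item[(ii)] $d\geq 3$ is prime, $V=\Z/d$, and $N\to\infty$ in $\cN$.
\end{enumerate}
Then for every $\Lambda>0$ and $a\in C(Y)$ we have
\[
\frac{1}{|V|^{\omega(N)}}\sum_{v\in V^{\omega(N)}}\bigg|\int_{Y'}(a\circ\pi_v)|\psi|^2-\int_Ya\bigg|\longrightarrow 0,
\]
uniformly over all connected finite covers $Y'$ of $Y_I(N)$ and all Laplace eigenfunctions $\psi$ on $Y'$ of eigenvalue at most $\Lambda$.
\end{theorem}

For a newform all terms of this sum are equal. We therefore obtain cases of the analogue of the conjecture of \cite{KMV}. By a newform on $Y_0(N)$ we mean a vector in an irreducible automorphic representation of $D^\times$ whose components at $p\mid N$ are generic of conductor $p$. By a Steinberg newform on $Y_I(N)$ we mean one for which these components are unramified twists of the Steinberg representation.

\begin{corollary}\label{cor:newforms}
The push-forward of $|\psi|^2$ to $Y$ under the standard projection equidistributes along any sequence of
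\begin{enumerate}
\item[(i)] newforms on $Y_0(N)$ of bounded eigenvalue, if $\omega(N)/\log\log N\to\infty$;
\item[(ii)] Steinberg newforms on $Y_I(N)$ of bounded eigenvalue, if $d\geq 3$ and $N\to\infty$ in $\cN$.
\end{enumerate}
\end{corollary}

Part (i) includes Maass newforms on compact Shimura curves.

\begin{remark}
Our results answer only a part of the question in \cite{LS}. The observables come from the base $Y$, whereas those of \cite{BM,BMMP} are arbitrary. The method needs many prime factors and says nothing about prime levels. The primality of $d$ is used to exclude intermediate subgroups. We give no rate of convergence.
\end{remark}

\begin{remark}
Invariance under the Atkin--Lehner group does not by itself force equidistribution. Suppose that all $p\mid N$ split in a fixed subfield $K\subset D$ of degree $d$, and that $\cO\cap K$ is maximal at these primes. Choosing the chains \eqref{eq:chain} in the apartments of $K^\times$ gives Atkin--Lehner orbits which project into a fixed compact subset of $Y$ of dimension at most $d-1$. The eigenfunction equation is needed to rule out concentration on such orbits.
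\end{remark}

\subsection{Comments on the proof}
The plan, positive entropy followed by measure rigidity, is that of Lindenstrauss \cite{Lin}. However, at bounded frequency and squarefree level there is no microlocal lift and no invariant flow, so the known measure classification theorems do not apply. The two ingredients have to be supplied differently.
\begin{itemize}
\item Positive entropy comes from the Laplacian, where in \cite{Lin,SV} it comes from Hecke operators. We adapt the non-localization argument of Brooks and Lindenstrauss \cite{BL} for graphs (see \cite{Thomas} for surfaces). Our kernel is built from spheres in the Cartan subspace, and works for every Laplace eigenvalue in any rank.
\item The group of the flow is replaced by the finite cube $V^{\omega(N)}$. We study the law of the flag at one prime $p$, conditioned on the flags at other primes. For a suitable amount of conditioning, this law is almost invariant under the rational elements which move us around the cube. Positive entropy makes these elements numerous, so they expand modulo $p$, and the law must be almost uniform.
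\end{itemize}
Deducing invariance from a commuting action goes back to Rudolph \cite{Rud} and Host \cite{Host}. The pigeonhole argument which selects the conditioning is in the spirit of Tao's entropy decrement \cite{Tao16}, and the expansion is obtained by the method of Bourgain and Gamburd \cite{BG}.

The difference between the two cases of Theorem \ref{thm:general} has a simple source. Each prime multiplies a certain large deviation exponent by $2$ in case (i) and by $3$ in case (ii), while the logarithms of the successive prime factors of a typical integer grow by a factor of $e$.

\section{Outline of proof and reduction steps}\label{sec:outline}

In this section we reduce our results to a spectral estimate and a geometric estimate. Implied constants may depend on $D$ and $\cO$. For a finite set of primes $M$ we put $N_M=\prod_{q\in M}q$. We treat both cases of Theorem \ref{thm:general} at once, using a permutation $\sigma$ of $V$ and an integer $b$:
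\[
\text{(i)}\quad \sigma(j)=1-j,\ \ b=2;\qquad\qquad\text{(ii)}\quad \sigma(j)=j+1,\ \ b=3.
\]

\subsection{The cube of degeneracy maps}\label{sec:cube}
Let $\cB_p$ be the set of homothety classes of lattices in $\Q_p^d$, with base point $o_p=[\Z_p^d]$. Let $\cC_p$ be the set of homothety classes of chains \eqref{eq:chain}. We call $[L_j]$ the $j$-th vertex of the chain.

Let $\Gamma_N$ be the image in $D^\times/\Q^\times$ of the elements of $\cO[1/N]^\times$ of positive reduced norm, and identify $\Gamma$ with its image. By Eichler's theorem \cite[Theorem 34.9]{Reiner}, $\Gamma_N$ acts transitively on $\prod_{p\mid N}\cB_p$, and the stabilizer of $(o_p)$ is $\Gamma$. Hence
\[
Y=\Gamma_N\bs\Big(S\times\prod_{p\mid N}\cB_p\Big),\qquad Y_I(N)=\Gamma_N\bs\Big(S\times\prod_{p\mid N}\cC_p\Big).
\]
Let $\Fl_p$ be the set of full flags in $\F_p^d$, and put $\Fl_L=\prod_{q\in L}\Fl_q$. Then $Y_I(N_L)\simeq\Gamma\bs(S\times\Fl_L)$, which is connected by strong approximation.

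Fix a bounded Borel set $F\subset S$ meeting each $\Gamma$-orbit once. Let $v\in V^{\omega(N)}$. Almost every $z\in Y_I(N)$ has a unique representative $(x^v,(c_p))$ such that $x^v\in F$ and the $v_p$-th vertex of $c_p$ is $o_p$ for all $p$. We call it the \emph{$v$-representative}. The chain $c_p$ then corresponds to a flag $\zeta_p^v\in\Fl_p$. We write $\eta_p^v$ for the $\sigma(v_p)$-th vertex of $c_p$. It is a neighbor of $o_p$, given by either the hyperplane or the line of $\zeta^v_p$, according to the value of $v_p$. The number of neighbors of each of these two kinds is $n_p=(p^d-1)/(p-1)$. We put $\zeta_L^v=(\zeta_q^v)_{q\in L}$ and $\eta_M^v=(\eta_q^v)_{q\in M}$.

For a set $M$ of primes dividing $N$, let $w=\sigma_Mv$ be obtained by applying $\sigma$ to the coordinates of $v$ in $M$. The \emph{transport} from $v$ to $w$ is the element $\tau\in\Gamma_N$ taking the $v$-representative of $z$ to its $w$-representative. It satisfies
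\begin{equation}\label{eq:transport}
\tau x^v=x^w,\qquad \tau^{-1}o_q=\eta_q^v\ \ (q\in M),\qquad \tau o_q=o_q,\ \ \tau\zeta_q^v=\zeta_q^w\ \ (q\notin M).
\end{equation}
In the last equation $\tau$ acts through its reduction in $\PGL_d(\F_q)$. Thus $\tau$ lies in the set $\cT(v,M)$ of elements of $\Gamma_N$ which satisfy $\tau F\cap F\neq\emptyset$, fix $o_q$ for $q\notin M$, and for which $\tau^{-1}o_q$ is a neighbor of $o_q$ of the same kind as $\eta_q^v$ for $q\in M$.

\subsection{The admissible levels}
We shall use only a few of the prime factors of $N$.

\begin{definition}\label{def:config}
Let $A\geq 2$ be an integer. A \emph{$(b,A)$-configuration} consists of distinct primes $q_1,\dots,q_l$, with $l\geq 1$, and a set $\cP$ of further primes, all of them at least $A$, such that
\[
\log q_j\geq b^j\ \ (1\leq j\leq l),\qquad \log p\leq b^{l+2}\ \ (p\in\cP),\qquad \sum_{p\in\cP}\log p\geq A\sum_{j=1}^l\log q_j.
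\]
We say that $N$ \emph{contains} the configuration if all these primes divide $N$.
\end{definition}

The following is proved in Appendix \ref{app:levels}. Part (ii) defines the set $\cN$.

\begin{proposition}\label{prop:levels}
\leavevmode
\begin{enumerate}
\item[(i)] If $N\to\infty$ and $\omega(N)/\log\log N\to\infty$, then for each $A$ the level $N$ eventually contains a $(2,A)$-configuration.
\item[(ii)] There is a set $\cN$ of levels, of density one among all levels, such that for each $A$ all large $N\in\cN$ contain a $(3,A)$-configuration.
\end{enumerate}
\end{proposition}

\subsection{The two main estimates}
Our notion of positive entropy is the following.

\begin{definition}
An absolutely continuous probability measure $\mu$ on $Y_I(N)$ is \emph{$(\eps,\beta)$-spread} if $\mu(\eta_M^v\in E)\leq\beta$ for all $v$, all non-empty sets $M$ of primes dividing $N$, and all sets $E$ with $|E|\leq N_M^\eps$.
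\end{definition}

\begin{theorem}[Spectral estimate]\label{thm:spectral}
Given $\Lambda,\beta>0$ there are $\eps,A_0>0$ with the following property. Suppose that all prime factors of $N$ are at least $A_0$. Let $\psi$ be a Laplace eigenfunction of eigenvalue at most $\Lambda$ on a connected finite cover of $Y_I(N)$. Then the push-forward of $|\psi|^2$ to $Y_I(N)$ is $(\eps,\beta)$-spread.
\end{theorem}

\begin{theorem}[Geometric estimate]\label{thm:rigidity}
Let $0<\delta<1$ and $\eps>0$, and let $A$ be sufficiently large in terms of $\delta$ and $\eps$. Let $N$ be the product of the primes of a $(b,A)$-configuration, and let $\mu$ be an $(\eps,\delta/40)$-spread measure on $Y_I(N)$. Then for every $1$-Lipschitz function $a:Y\to[-1,1]$ of mean zero,
\[
\frac{1}{|V|^{\omega(N)}}\sum_{v\in V^{\omega(N)}}\bigg|\int a\circ\pi_v\,d\mu\bigg|\leq\delta.
\]
\end{theorem}

Theorem \ref{thm:rigidity} is a statement about measures, and no invariance is assumed in it. We prove the two theorems in Sections \ref{sec:spectral} and \ref{sec:geometric}.

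\subsection{Reduction to the two main estimates}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By linearity and density we may take $a$ as in Theorem \ref{thm:rigidity}. Given $\delta$, let $\eps$ and $A_0$ be provided by Theorem \ref{thm:spectral} for $\beta=\delta/40$, and take $A\geq A_0$ large enough for Theorem \ref{thm:rigidity}. By Proposition \ref{prop:levels}, $N$ eventually contains a $(b,A)$-configuration. Let $N'$ be the product of its primes.

Fix the coordinates of $v$ at the primes dividing $N/N'$. This choice defines a covering $Y_I(N)\to Y_I(N')$, and the maps $\pi_v$ with these fixed coordinates are its composites with the degeneracy maps of $Y_I(N')$. The two theorems, applied at level $N'$, bound the average over the remaining coordinates by $\delta$. It remains to average over the fixed ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $\pi_v$ is the composite of $\pi_0$ with an element of the Atkin--Lehner group. If $|\psi|$ is invariant under this group, all the terms in Theorem \ref{thm:general} are equal.
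\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:newforms}]
The Iwahori-fixed vectors of a twisted Steinberg representation form a line, which is preserved by the normalizer of the Iwahori subgroup. In (ii), $|\psi|$ is therefore Atkin--Lehner invariant, and we conclude as before.

For (i), view $\psi$ as a function on $D^\times\bs D_{\mathbb A}^\times/\R_{>0}$. Fix $p\mid N$, and put $K_p=\GL_d(\Z_p)$ and $g={\rm diag}(1,\dots,1,p)$. Then $J=K_p\cap gK_pg^{-1}$ is the stabilizer in $K_p$ of a hyperplane of $\F_p^d$, and $J'=g^{-1}Jg$ is the stabilizer of a line. Changing $v_p$ from $0$ to $1$ replaces the right-$K_p$-invariant function $f=a\circ\pi_v$ by $x\mapsto f(xg)$. So it is enough to show that $\int f|\psi|^2=\int f|\psi'|^2$, where $\psi'(x)=\psi(xg^{-1})$.

The representation of $\GL_d(\Q_p)$ generated by $\psi$ has no non-zero $K_p$-fixed vector, and its $J$-fixed vectors form a line \cite{JPSS}. Its $J'$-fixed vectors thus form the line $\C\psi'$. The $K_p$-span $U$ of $\psi$ is a quotient of $\ell^2(K_p/J)$. Since $K_p$ is doubly transitive on hyperplanes, $\ell^2(K_p/J)$ is the sum of the trivial representation and an irreducible one, and $U$ must be the latter. As $J'$ has two orbits on hyperplanes, $U$ has a non-zero $J'$-fixed vector, and so $\psi'\in U$. By Schur's lemma, the $K_p$-invariant Hermitian form $\int f\,u\overline{u'}$ on $U$ is a multiple of the inner product. The claim follows from $\|\psi'\|=\|\psi\|$.
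\end{proof}

\section{Arithmetic preliminaries}\label{sec:arith}

\subsection{Subgroups}
An element of $D^\times/\Q^\times$ has a primitive representative in $\cO$, unique up to sign. Its \emph{height} is the length of this representative for a fixed Euclidean norm on $D\otimes\R$. We say that a subgroup of $D^\times/\Q^\times$ is \emph{small} if it is finite or normalizes a subfield $K\subset D$ of degree $d$. Finite subgroups have bounded order by Minkowski's theorem, and $K^\times$ has index at most $d$ in its normalizer.

The next lemma is the only place where we need $d$ to be prime. It is well known (compare \cite{SV}).

\begin{lemma}\label{lem:small}
A subgroup of $D^\times/\Q^\times$ is either small or Zariski dense in $\PGL_1(D)$.
\end{lemma}

\begin{proof}
Suppose that the subgroup is infinite, and let $\mathbf H$ be the identity component of its Zariski closure. Since $D$ has no non-zero nilpotent elements, $\mathbf H$ is not unipotent. It therefore contains a non-trivial $\Q$-torus, which lies in the maximal torus $\mathbf T$ defined by some subfield $K$ of degree $d$. The Galois group acts on the embeddings of $K$ through a group containing a $d$-cycle, and this cycle acts irreducibly on $\Q^d/\Q$. Hence $\mathbf T$ has no proper non-trivial $\Q$-subtorus, and $\mathbf T\subset\mathbf H$.

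If $\mathbf H=\mathbf T$, the subgroup normalizes $K$. Otherwise the Lie algebra of $\mathbf H$ contains a root vector $E_{i,j}$. Label the embeddings by $\Z/d$ so that the cycle is a translation. The Lie algebra then contains $E_{i+s,j+s}$ for all $s$, and these generate $\mathfrak{sl}_d$.
\end{proof}

We next record a quantitative form of strong approximation (compare \cite{Bre}).

\begin{lemma}\label{lem:SA}
There are constants $C,p_0$ with the following property. Let $\Sigma\subset D^\times/\Q^\times$ be a set of elements of height at most $H$, where $H\geq 2$, generating a group which is not small. Then there is an integer $1\leq n\leq H^C$ such that, for each prime $p\geq p_0$ not dividing $n$ at which $\Sigma$ fixes $o_p$, the reduction of $\langle\Sigma\rangle$ in $\PGL_d(\F_p)$ contains $\PSL_d(\F_p)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:small}, the adjoint action of $\langle\Sigma\rangle$ spans the endomorphism algebra of the trace zero part of $D$. Words of length at most $d^4$ already span it. Represent the adjoint action of $\alpha\in\cO$ by the integral map $X\mapsto\Nrd(\alpha)\,\alpha X\alpha^{-1}$. Choosing a basis among the words, we obtain a non-zero determinant of size $H^{O(1)}$. If $p$ does not divide it, the reduction $G_p$ of $\langle\Sigma\rangle$ acts absolutely irreducibly on $\mathfrak{sl}_d(\F_p)$.

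Let $\tilde G_p$ be the preimage of $G_p$ in $\GL_d(\F_p)$. Suppose first that $p$ divides $|\tilde G_p|$. The logarithms of the elements of order $p$ span a non-zero invariant subspace, hence all of $\mathfrak{sl}_d(\F_p)$. The one-parameter groups through these elements then generate the algebraic group $\SL_d$. Nori's theorem \cite[Theorem B]{Nori} gives $\tilde G_p\supset\SL_d(\F_p)$.

Suppose next that $p\nmid|\tilde G_p|$. By Jordan's theorem, $\tilde G_p$ has an abelian normal subgroup of bounded index. The trace zero part of its span is a proper invariant subspace, so the subgroup consists of scalars. Thus $|G_p|\leq C'$ for a constant $C'$. Now the infinite group $\langle\Sigma\rangle$ has $C'+1$ distinct elements of word length at most $C'$, and two of these have the same reduction. Their representatives in $\cO$ are linearly independent, so $p$ divides a non-zero $2\times2$ minor of size $H^{O(1)}$. We take for $n$ the absolute value of the product of the determinant and of one such minor for each pair.
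\end{proof}

\subsection{Transports}

\begin{lemma}\label{lem:transport}
There are constants $C_0,C_1\geq 1$ such that the following hold for all $v$ and all non-empty $M$.
\begin{enumerate}
\item[(a)] At most $C_0$ elements $\tau\in\cT(v,M)$ have a given value of $(\tau^{-1}o_q)_{q\in M}$.
\item[(b)] For $p\notin M$, the reduction of $\cT(v,M)$ lies in one coset of $\PSL_d(\F_p)$.
\item[(c)] Let $T$ be a set of primes $p\geq p_0$ dividing $N$, disjoint from $M$, with $N_T>N_M^{C_1}$. Suppose that $\Sigma\subset\cT(v,M)$ reduces, for each $p\in T$, into one left coset of a proper subgroup of $\PSL_d(\F_p)$. Then $|\Sigma|\ll d^{2d|M|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two elements as in (a) differ by an element of $\Gamma$ which moves a point of $F$ a bounded distance. This proves (a).

The primitive representative $\alpha$ of $\tau\in\cT(v,M)$ is a unit outside $M$. At $q\in M$ its reduced norm has valuation $1$ or $d-1$, depending only on $v_q$. We may take $\Nrd\alpha>0$, so $\Nrd\alpha$ is a fixed divisor of $N_M^{d-1}$. This proves (b). Moreover $\alpha/(\Nrd\alpha)^{1/d}$ lies in a fixed compact subset of $\SL_d(\R)$, so that $\tau$ has height $O(N_M)$.

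For (c), fix $\tau_0\in\Sigma$. The elements of $\tau_0^{-1}\Sigma$ have height $N_M^{O(1)}$. If $C_1$ is large, Lemma \ref{lem:SA} shows that they generate a small group, and we may assume that it normalizes a field $K$. Then $\Sigma$ splits into at most $d$ classes, with $\tau^{-1}\tau'\in K^\times/\Q^\times$ inside each class.

The primitive representative $\alpha$ of such a $\tau^{-1}\tau'$ is an integer of $K$ whose norm divides $N_M^{d(d-1)}$, and whose conjugates all have size $\asymp|\Nrd\alpha|^{1/d}$. There are at most $d^{2d|M|}$ ideals of $K$ with norm dividing $N_M^{d(d-1)}$. Two such $\alpha$ generating the same ideal differ by a unit with bounded conjugates, and there are $O(1)$ of these, uniformly in $K$.
\end{proof}

\subsection{A spectral gap}
Let $p\notin L$. We write $T_p^+$ and $T_p^-$ for the operators on $L^2(Y_I(N_L))$ which average over the $n_p$ neighbors at $p$ of each kind. They are adjoint to one another. On the functions of mean zero they satisfy, uniformly in $L$,
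\begin{equation}\label{eq:gap}
\|T_p^\pm\|\ll p^{-1/4}.
\end{equation}
Indeed, $T_p^-T_p^+=n_p^{-1}+(1-n_p^{-1})T'$, where $T'$ averages over the double coset of the matrix ${\rm diag}(p,1,\dots,1,p^{-1})$. By strong approximation, the functions of mean zero generate a representation of $\SL_d(\Q_p)$ without invariant vectors. Hence $\|T'\|\ll p^{-1/2}$. This follows from Oh's uniform bound on matrix coefficients \cite{Oh} when $d\geq 3$, and from the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound when $d=2$; see \cite{COU}.

\section{Spectral side}\label{sec:spectral}

We now prove Theorem \ref{thm:spectral}.

\subsection{A kernel}
Identify the dual of the Cartan subspace with $\R^{r}$, where $r=d-1$. We normalize the spherical function $\varphi_\lambda$ to be tempered for real $\lambda$, with Laplace eigenvalue $|\rho|^2+|\lambda|^2$. The spectrum of $\sqrt{\Delta-|\rho|^2}$ on any quotient of $S$ lies in $\R\cup i\R$. Write the eigenvalue of $\psi$ as $|\rho|^2+t_0^2$, where $t_0\in[0,\sqrt\Lambda]\cup i[0,|\rho|]$.

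Let $h$ be an even entire function of exponential type at most $R$, which is $O(|t|^{-2d^2})$ on $\R$. By finite propagation speed and spherical inversion \cite[Chapter IV]{Hel}, the operator $h(\sqrt{\Delta-|\rho|^2})$ acts on every quotient as convolution with a continuous radial kernel $k$, supported in the ball of radius $R$. Up to a constant factor,
\begin{equation}\label{eq:inversion}
k(x)=\int_{\R^r}h(|\lambda|)\,\varphi_\lambda(x)\,|\mathbf c(\lambda)|^{-2}\,d\lambda.
\end{equation}

\begin{lemma}\label{lem:kernel}
There is a constant $C$ with the following property. Let $n\geq 2$, and let $R$ be large in terms of $n$ and $\Lambda$. Then there is $h$ as above, real on $\R\cup i\R$, such that
\[
h\geq -Cn\ \text{ on }\ \R\cup i\R,\qquad h(t_0)\geq n^2/C,\qquad \sup|k|\leq \exp(-R/Cn^2).
\]
\end{lemma}

\begin{proof}
Let $B(|\lambda|)$ be the Fourier transform of the uniform probability measure on the unit sphere of $\R^r$. The function $B$ is even and entire of type $1$. We have $B\geq 1$ on $i\R$, $B\geq\frac12$ on $[-1,1]$, and $|B(y)|\ll(1+|y|)^{-(r-1)/2}$ on $\R$. By the asymptotics of Bessel functions there is $C_2\geq 16\pi d$ such that every interval of length $2\pi$ in $[C_2,\infty)$ contains a point $y$ with $B(y)\gg y^{-(r-1)/2}$.

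We define a number $T$ and functions $P_1,\dots,P_n$, distinguishing two cases.

If $t_0$ is real and $t_0\geq 4C_2n/R$, put $T=R/4n$, so that $t_0T\geq C_2$. Choose $r_j\in[jT,jT+2\pi/t_0]$ with $B(r_jt_0)\gg(r_jt_0)^{-(r-1)/2}$, and put
\[
P_j(t)=(r_jt_0)^{(r-1)/2}\,B(r_jt)\,\sin^{4d}\Big(\frac{\pi t}{2t_0}\Big).
\]
The last factor has type at most $T/8$, and $r_j\leq(j+\frac14)T$.

Otherwise put $T=R/(4C_2n^2)$, $r_j=jT$ and $P_j(t)=B(r_jt)$. In this case $t_0$ is imaginary, or else $r_jt_0\leq 1$ for all $j$.

In both cases $P_j$ is real and $O(1)$ on $\R$, non-negative on $i\R$, and $P_j(t_0)\gg 1$. Moreover $|r_i-r_j|\geq\frac34T$ for $i\neq j$. Put $\chi(t)=\big(X\sin(t/X)/t\big)^{2d^2}$, where $X=X(d,\Lambda)$ is so large that $\chi$ has type at most $1$ and $\chi(t_0)\geq\frac12$. We define
\[
h=\chi\sum_{i\neq j}P_iP_j=\chi\Big(\Big(\sum_jP_j\Big)^2-\sum_jP_j^2\Big).
\]
This function has type at most $R$. It is non-negative on $i\R$, at least $-Cn$ on $\R$, and $h(t_0)\gg n^2$.

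It remains to bound $k$. For $i\neq j$, the product $B(r_i|\lambda|)B(r_j|\lambda|)$ is an average of characters $e^{i\langle\lambda,H\rangle}$ with $|H|\geq\frac34T$. The density $|\mathbf c(\lambda)|^{-2}$ is a product of factors $y\tanh\pi y$ with $y$ linear in $\lambda$. So there is $\vartheta>0$ such that it is holomorphic and polynomially bounded in the tube $|\Im\lambda|\leq\vartheta$. Decreasing $\vartheta$, we also have $|\varphi_\lambda|\leq 1$ in this tube, by the Helgason--Johnson theorem \cite[Chapter IV, Theorem 8.1]{Hel}.

For each $H$, shift the contour in \eqref{eq:inversion} by $i\vartheta H/|H|$. The character contributes at most $e^{-3\vartheta T/4}$. Since $|\Im\sqrt{\langle\lambda,\lambda\rangle}|\leq|\Im\lambda|$, the two sine factors, if present, contribute at most $e^{\vartheta T/4}$, and $\chi$ keeps the integral convergent. Hence $\sup|k|\ll_\Lambda n^2R^{d}e^{-\vartheta T/2}$. As $T\gg R/n^2$, the lemma follows.
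\end{proof}

\subsection{Counting short loops}
Fix $v$ and $M$, and let $\Omega$ be the set of possible values of $\eta_M^v$. It is a product of sets of lines or of hyperplanes, on which $\Gamma$ acts.

\begin{lemma}\label{lem:loops}
There is $c_0>0$ such that the following holds if the primes of $M$ are large enough. Put $R=c_0\log N_M$. For any $x\in S$ and $\eta_0,\eta\in\Omega$, the number of $\gamma\in\Gamma$ with $\gamma\eta_0=\eta$ and ${\rm dist}(\gamma x,F)\leq R$ is $O(R^d)$.
\end{lemma}

\begin{proof}
If $\gamma,\gamma'$ are two such elements, then $\gamma'\gamma^{-1}$ fixes $\eta$ and moves a point of $F$ a distance at most $2R+O(1)$. It thus has height $e^{O(R)}$. Let $\Sigma$ be the set of these quotients. Modulo each $q\in M$, the group $\langle\Sigma\rangle$ fixes a line or a hyperplane. If it were not small, the integer $n=e^{O(R)}$ of Lemma \ref{lem:SA} would be divisible by $N_M$, which is impossible for small $c_0$.

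So $\langle\Sigma\rangle$ has bounded order or normalizes a field $K$. In the second case, two elements of $\Sigma$ in the same coset of $K^\times$ differ by a unit of $K$ with conjugates of size $e^{O(R)}$. A ball of radius one in the logarithmic embedding contains $O(1)$ units, uniformly in $K$. There are therefore $O(R^d)$ such units.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}}
Let $E\subset\Omega$ with $|E|\leq N_M^\eps$. Let $\tilde E$ be the set of points of the cover $Y'$ at which $\eta_M^v\in E$, and put $u=\mathbf 1_{\tilde E}\psi$ and $m=\|u\|^2$. We must show that $m\leq\beta$.

Let $\mathbf K$ be the operator given by Lemma \ref{lem:kernel} with $R=c_0\log N_M$. Since $\langle u,\psi\rangle=m$, we may write $u=m\psi+u'$ with $u'\perp\psi$. The first two properties of $h$ give
\begin{equation}\label{eq:lower}
\langle\mathbf Ku,u\rangle\geq C^{-1}n^2m^2-Cnm.
\end{equation}

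The set $\tilde E$ is the preimage of $F\times E$ under the covering $Y'\to\Gamma\bs(S\times\Omega)$ given by $(x^v,\eta_M^v)$. We may normalize the universal covering $S\to Y'$ so that its composite with this map is $y\mapsto\Gamma(y,\eta_0)$. The preimage of $\tilde E$ in $S$ is then the union of the sets $\gamma^{-1}F$ with $\gamma\eta_0\in E$. By Lemma \ref{lem:loops}, it meets any ball of radius $R$ in volume $O(|E|R^d)$. Schur's test now gives
\begin{equation}\label{eq:upper}
\langle\mathbf Ku,u\rangle\ll m\,N_M^\eps R^d\exp(-R/Cn^2).
\end{equation}
Take $\eps=c_0/(2Cn^2)$. If $A_0$ is large in terms of $n$ and $\Lambda$, the bound \eqref{eq:upper} gives $\langle\mathbf Ku,u\rangle\leq m$. Comparing with \eqref{eq:lower} we find $m\ll 1/n$, and it suffices to take $n$ large in terms of $\beta$. \qed

\section{Geometric side}\label{sec:geometric}

We now prove Theorem \ref{thm:rigidity}. Put $\beta=\delta/40$, and
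\[
L_*=\{q_1,\dots,q_l\},\qquad P=\exp(b^{l+2}),\qquad W=\sum_{p\in\cP}\log p,\qquad w_p=\frac{\log p}{W}.
\]
By Definition \ref{def:config}, every $p\in\cP$ satisfies $A\leq p\leq P$, and
\begin{equation}\label{eq:sizes}
\log N_{L_*}\leq W/A,\qquad \log P\leq 9W/A.
\end{equation}
Throughout this section, $o(1)$ denotes a quantity which tends to $0$ as $A\to\infty$ with $\delta$ and $\eps$ fixed, uniformly in all other data.

\subsection{Biased faces are rare}
For a set $L$ of primes and a function $s:V^L\to[-1,1]$, define a function on $Y_I(N_L)$ by
\[
\Phi_s=\frac{1}{|V|^{|L|}}\sum_{u\in V^L}s(u)\,a\circ\pi_u.
\]
The primes $q_j$ serve only to prove the next bound, which concerns the uniform measure.

\begin{proposition}\label{prop:rare}
If $L\supset L_*$, the set where $|\Phi_s|\geq\delta/8$ has uniform measure at most $2P^{-\delta^2/10^4}$.
\end{proposition}

\begin{proof}
Put $m_L(\lambda)=\sup_s\int\exp(\lambda\Phi_s)\geq 1$ for $\lambda>0$. By Hoeffding's lemma, $m_\emptyset(\lambda)\leq e^{\lambda^2/2}$. Let $p\notin L$. Taking the $j$-th vertex at $p$ gives measure preserving maps $\varpi_j:Y_I(pN_L)\to Y_I(N_L)$. A function $\Phi_s$ of level $pN_L$ is the average over $j\in V$ of functions $\Phi_{s_j}\circ\varpi_j$. By convexity, $m_{L\cup\{p\}}\leq m_L$. We claim the stronger bound
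\begin{equation}\label{eq:recursion}
m_{L\cup\{p\}}(\lambda)\leq m_L(\lambda/b)^b+O(p^{-1/4}e^\lambda).
\end{equation}
Put $f_j=\exp(\lambda\Phi_{s_j}/b)$, so that $0\leq f_j\leq e^{\lambda/b}$. In case (i) the integral to be bounded is $\langle f_0,T_p^+f_1\rangle$, and \eqref{eq:recursion} follows from \eqref{eq:gap}.

In case (ii), the average over $\Z/d$ is an average of averages over the triples $\{j-1,j,j+1\}$. By convexity, it suffices to bound
\[
\int(f_{j-1}\circ\varpi_{j-1})(f_j\circ\varpi_j)(f_{j+1}\circ\varpi_{j+1}).
\]
Given the $j$-th vertex, the other two form a uniformly distributed pair consisting of a line and a hyperplane containing it. Each line of $\F_p^d$ lies in $k_1=(p^{d-1}-1)/(p-1)$ hyperplanes, and each pair of lines in $k_2=(p^{d-2}-1)/(p-1)$. The normalized incidence operator therefore has norm $\sqrt{k_1-k_2}/k_1\leq p^{-1/2}$ on functions of mean zero. So the integral equals
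\[
\int f_j\,(T_p^-f_{j-1})(T_p^+f_{j+1})+O(p^{-1/2}e^\lambda),
\]
and \eqref{eq:recursion} again follows from \eqref{eq:gap}.

Now put $\lambda_0=\delta/100$, $\lambda_j=b^j\lambda_0$, and $\ell_j=\log m_{\{q_1,\dots,q_j\}}(\lambda_j)$. Since $\log q_j\geq b^j$ we have $e^{\lambda_j}\leq q_j^{1/8}$, and \eqref{eq:recursion} gives $\ell_j\leq b\,\ell_{j-1}+O(A^{-1/8})$. Hence
\[
\log m_L(\lambda_l)\leq\ell_l\leq b^l\big(\lambda_0^2/2+O(A^{-1/8})\big)\leq b^l\lambda_0^2.
\]
By Markov's inequality, the set where $\Phi_s\geq\delta/8$ has measure at most $\exp(-b^l\lambda_0(\delta/8-\lambda_0))$. As $\log P\leq 9b^l$, this is at most $P^{-\delta^2/10^4}$. The same applies to $-s$.
\end{proof}

\subsection{Transports expand}
A measure on $\cT(v,M)$ acts by convolution on functions on $\Fl_p$, for each $p\notin M$. We show that a measure with small atoms has a spectral gap at most primes, once a small part of it is removed.

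\begin{proposition}\label{prop:expand}
There is $\kappa>0$, depending only on $D$, $\eps$ and $\beta$, with the following property. Let $t_0>0$, and let $A$ be large in terms of $t_0,\eps,\beta$. Suppose that $M\subset\cP$ satisfies
\[
t_0W\leq\log N_M\leq\beta W/8C_1.
\]
Let $\nu$ be a measure on $\cT(v,M)$ of mass at most $1$, whose atoms are at most $N_M^{-\eps/2}$. Then there are sets $U_p\subset\cT(v,M)$, for $p\in\cP\smallsetminus M$, such that
\begin{equation}\label{eq:discard}
\sum_{p\in\cP\smallsetminus M}w_p\,\nu(U_p)\leq\beta,
\end{equation}
and such that the restriction of $\nu$ to the complement of $U_p$ has norm at most $p^{-\kappa}$ on the functions of mean zero on $\Fl_p$.
\end{proposition}

\begin{proof}
Put $c=\eps\beta/128C_1$. For each $p$, we successively remove left cosets of proper subgroups of $\PSL_d(\F_p)$ which carry more than $p^{-c}$ of the remaining mass. The process stops after at most $p^c$ steps. Let $U_p$ be the set of $\tau$ reducing into a removed coset. The bound on the norm follows from Lemma \ref{lem:transport}(b) and Lemma \ref{lem:BG}.

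Suppose that \eqref{eq:discard} fails. Then there is a set of $\tau$, of $\nu$-mass at least $\beta/2$, for which
\[
\sum_{p:\,\tau\in U_p}\log p\geq\beta W/2.
\]
Form a random set $T\subset\cP\smallsetminus M$ by including each prime independently with probability $8C_1\log N_M/\beta W\leq 1$. For each of these $\tau$, put $T(\tau)=\{p\in T:\tau\in U_p\}$. The mean of $\log N_{T(\tau)}$ is at least $4C_1\log N_M$. Its variance is at most $\log P$ times its mean, and $\log P=o(\log N_M)$ by \eqref{eq:sizes}. We apply Chebyshev's inequality to this variable and to $\log N_T$. We find a set $T$ with $N_T\leq N_M^{16C_1/\beta}$ such that $N_{T(\tau)}\geq N_M^{2C_1}$ for a set of $\tau$ of $\nu$-mass at least $\beta/4$.

Sort these $\tau$ according to the set $T(\tau)$ and to a choice, for each $p\in T(\tau)$, of a removed coset containing $\tau$. The number of classes is at most
\[
\prod_{p\in T}(1+p^c)\leq N_T^{2c}\leq N_M^{\eps/4}.
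\]
By Lemma \ref{lem:transport}(c), each class has $O(d^{2d|M|})=N_M^{o(1)}$ elements. Hence $\beta/4\leq N_M^{-\eps/4+o(1)}$, which is false for large $A$.
\end{proof}

\subsection{Positive entropy implies full entropy}
From now on $z$ is a random point of $Y_I(N)$ with law $\mu$. We also choose the following \emph{labels}, independently of $z$ and of each other:
\begin{itemize}
\item a uniformly distributed $v\in V^{\omega(N)}$;
\item a prime $p\in\cP$, with probability $w_p$;
\item uniformly distributed numbers $\xi_q\in[0,1]$, for $q\in\cP$.
\end{itemize}
For $0<t\leq\frac12$ we put
\[
L(t)=L_*\cup\{q\in\cP\smallsetminus\{p\}:\xi_q<t\}.
\]
We write $\Pr$ for the joint probability and $\E$ for the average over the labels. Shannon entropies $H(\cdot)$ and laws $\mu(\cdot)$ of functions of $z$ are always computed with the labels held fixed. For instance, $\mu(\zeta\mid Z)$ denotes the conditional probability of the observed value of $\zeta$ given the observed value of $Z$.

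\begin{proposition}\label{prop:full}
Put $\theta=\delta^2/10^5$. There are $t_0>0$, depending only on $D,\delta,\eps$, and $t\in[t_0,\frac12]$ such that, with $L=L(t)$,
\[
\Pr\Big(\mu(\zeta_p^v\mid\zeta_L^v)>p^\theta/|\Fl_p|\Big)\leq 5\beta+o(1).
\]
\end{proposition}

\begin{proof}
We may assume that $\eps\leq 1$. With $\kappa$ as in Proposition \ref{prop:expand}, put
\[
\kappa'=\tfrac14\min(\theta,\kappa),\qquad J=\Big\lceil\frac{2d^2}{\beta\kappa'}\Big\rceil,\qquad Q=1+\frac{16d^2}{\eps},\qquad t_j=\frac{\beta}{16C_1}\,Q^{j-J}\quad(0\leq j\leq J).
\]

\smallskip\noindent\emph{Step 1: choosing the amount of conditioning.} The function
\[
\mathsf h(t)=\E\Big[\frac{H(\zeta_p^v\mid\zeta^v_{L(t)})}{\log p}\Big]
\]
is non-increasing, with values in $[0,d^2]$. So there is $j<J$ such that $t=t_j$ and $t'=t_{j+1}$ satisfy $\mathsf h(t)-\mathsf h(t')\leq d^2/J$. Put $L=L(t)$, $M=L(t')\smallsetminus L$ and $w=\sigma_Mv$. Let $\tau$ be the transport from $v$ to $w$, and abbreviate
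\[
Z=\zeta_L^v,\qquad Z'=\zeta_L^w,\qquad \zeta=\zeta_p^v,\qquad\zeta'=\zeta_p^w.
\]
By \eqref{eq:transport} we have $Z'=\tau Z$ and $\zeta'=\tau\zeta$. In particular $\mu(\zeta\mid Z,\tau)=\mu(\zeta'\mid Z',\tau)$.

\smallskip\noindent\emph{Step 2: approximate invariance.} By Lemma \ref{lem:transport}(a), $\tau$ takes at most $C_0$ values once $\zeta^v_{L\cup M}$ is known. Therefore
\[
H(\zeta\mid Z,\tau)\geq H(\zeta\mid\zeta^v_{L\cup M},\tau)\geq H(\zeta\mid\zeta^v_{L\cup M})-\log C_0.
\]
For fixed labels, the random variable $\iota=\log\big(\mu(\zeta\mid Z,\tau)/\mu(\zeta\mid Z)\big)$ has mean $H(\zeta\mid Z)-H(\zeta\mid Z,\tau)$. Its negative part has mean at most $1$, because $\mu(\iota<-y)\leq e^{-y}$. Hence the positive part of $\iota/\log p$ has total mean at most $d^2/J+o(1)$. By Markov's inequality, $\Pr(\iota>\kappa'\log p)\leq\beta$ for large $A$.

The same argument applies to $\zeta'$ and $Z'$. Indeed, $(w,p,L,M)$ has the same law as $(v,p,L,M)$, and $H(\zeta'\mid Z',\tau)=H(\zeta\mid Z,\tau)$. So, outside an event of probability at most $2\beta$,
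\begin{equation}\label{eq:invariance}
\mu(\zeta\mid Z,\tau)\leq p^{\kappa'}\sqrt{\mu(\zeta\mid Z)\,\mu(\zeta'\mid Z')}.
\end{equation}

\smallskip\noindent\emph{Step 3: the transport has small atoms.} By \eqref{eq:sizes} and Chebyshev's inequality, with probability $1-o(1)$ the labels satisfy
\begin{equation}\label{eq:labels}
\log N_L\leq 2tW,\qquad \tfrac12(t'-t)W\leq\log N_M\leq 2t'W.
\end{equation}
We assume this from now on. Then $M$ satisfies the hypothesis of Proposition \ref{prop:expand}, and the choice of $Q$ gives $|\Fl_L|^2\leq N_L^{2d^2}\leq N_M^{\eps/2}$.

Call a value of $\tau$ \emph{popular} for a value of $(Z,Z')$ if $\mu(\tau\mid Z,Z')>N_M^{-\eps/2}$. At most $|\Fl_L|^2N_M^{\eps/2}\leq N_M^\eps$ values of $\tau$ are popular for some pair. Now $\tau$ determines $\eta_M^v$, and $\mu$ is $(\eps,\beta)$-spread. So $\tau$ is popular for $(Z,Z')$ with probability at most $\beta$.

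Let $\nu$ be the conditional law of $\tau$ given $(Z,Z')$, restricted to the values which are not popular. It depends on $v,L,M,Z,Z'$, but not on $p$. Let $U_p$ be the sets attached to $\nu$ by Proposition \ref{prop:expand}.

The law of $(L,M,p)$ can also be obtained as follows: sample $L$ and $M$ from all of $\cP$, choose $p$ independently with probability $w_p$, and condition on the event $p\notin L\cup M$. This event has probability $1-t'\geq\frac12$. Hence \eqref{eq:discard} shows that the probability that $\tau$ is not popular and lies in $U_p$ is at most $2\beta$.

\smallskip\noindent\emph{Step 4: using the expansion.} Let $\cG$ be the event that $\mu(\zeta\mid Z)>p^\theta/|\Fl_p|$, that \eqref{eq:invariance} holds, and that $\tau$ is not popular and lies outside $U_p$. Fix the labels and the values of $Z$ and $Z'$. Define functions on $\Fl_p$ by
\[
f(\zeta)=\sqrt{\mu(\zeta\mid Z)}\cdot\mathbf 1\big[\mu(\zeta\mid Z)>p^\theta/|\Fl_p|\big],\qquad f'(\zeta')=\sqrt{\mu(\zeta'\mid Z')}.
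\]
Both have $\ell^2$-norm at most $1$. The support of $f$ has density at most $p^{-\theta}$, so the projection of $f$ to the constants has norm at most $p^{-\theta/2}$. By \eqref{eq:invariance} and Proposition \ref{prop:expand},
\[
\mu(\cG\mid Z,Z')\leq p^{\kappa'}\sum_{\tau\notin U_p}\nu(\tau)\sum_{\zeta\in\Fl_p}f(\zeta)f'(\tau\zeta)\leq p^{\kappa'}\big(p^{-\theta/2}+p^{-\kappa}\big)=o(1).
\]
The events discarded in Steps 2 and 3 have total probability at most $5\beta+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigidity}}
Suppose that the conclusion fails. Let $s_v=\pm1$ be the sign of $\int a\circ\pi_v\,d\mu$, and put $g_z(v)=s_v\,a(\pi_vz)$. The mean of $g_z(v)$ over $v$ and $z$ exceeds $\delta$.

Let $L=L(t)$ be as in Proposition \ref{prop:full}. Let $\Phi(v)$ be the average of $g_z$ over the face of the cube consisting of the vertices which agree with $v$ outside $L$. We now put $w=\sigma_{\{p\}}v$. We shall estimate in two ways the probability that the two parallel faces through $v$ and $w$ are both biased.

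\smallskip\noindent\emph{Lower bound.} Since $\Phi(v)\leq 1$ has mean greater than $\delta$, we have $\Pr(\Phi(v)\geq\delta/2)\geq\delta/2$. Fix $z$, and let $g_z=\sum_Tg_T$ be the orthogonal decomposition in which $g_T$ depends only on the coordinates in $T$ and has mean zero in each of them. Then $\Phi=\sum_{T\cap L=\emptyset}g_T$, and so
\[
\E\big(\Phi(v)-\Phi(w)\big)^2\leq 4\sum_T\|g_T\|_2^2\,\Pr(p\in T,\ T\cap L=\emptyset).
\]
If $|T\cap\cP|=k$, the last probability is at most $k(1-t)^{k-1}\log P/W\leq\log P/tW=o(1)$. Since $\sum_T\|g_T\|_2^2\leq 1$, we obtain
\begin{equation}\label{eq:both}
\Pr\big(\Phi(v)\geq\delta/4,\ \Phi(w)\geq\delta/4\big)\geq\delta/2-o(1).
\end{equation}

\smallskip\noindent\emph{Upper bound.} Fix the labels. We have $\Phi(v)=\Phi_s(x^v,\zeta_L^v)$, where $\Phi_s$ is a function as in Proposition \ref{prop:rare}, viewed on $\Gamma\bs(S\times\Fl_L)\simeq Y_I(N_L)$. It is $1$-Lipschitz in the first variable. Let $E$ be the set of $Z\in\Fl_L$ such that $\Phi_s(x,Z)\geq\delta/4$ for some $x\in F$. For each such $Z$ we have $\Phi_s(\cdot,Z)\geq\delta/8$ on a ball of radius $\delta/8$ centered in $F$. Proposition \ref{prop:rare} therefore gives
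\begin{equation}\label{eq:E}
|E|\ll_\delta P^{-\delta^2/10^4}|\Fl_L|.
\end{equation}
Define $E'$ in the same way from $w$. It also satisfies \eqref{eq:E}.

Put $Z=\zeta_L^v$ and $Z'=\zeta_L^w=\tau Z$, where $\tau\in\cT(v,\{p\})$ is the transport. Let $\cG$ be the event that
\[
Z\in E,\qquad Z'\in E',\qquad \mu(\zeta_p^v\mid Z)\leq p^\theta/|\Fl_p|,\qquad\mu(\zeta_p^w\mid Z')\leq p^\theta/|\Fl_p|.
\]
By \eqref{eq:both} and Proposition \ref{prop:full}, applied to $v$ and to $w$,
\begin{equation}\label{eq:Glower}
\Pr(\cG)\geq\delta/2-10\beta-o(1)=\delta/4-o(1).
\end{equation}

A value of $\tau$ determines the line or the hyperplane of $\zeta_p^v$, and so confines $\zeta_p^v$ to $|\Fl_p|/n_p$ values. The part of $\cG$ with given $Z$ and $\tau$ thus has measure at most $\mu(Z)p^\theta/n_p$. Arguing with $\zeta_p^w$, it also has measure at most $\mu(Z')p^\theta/n_p$. Define $u(Z)=\sqrt{\mu(Z)}\,\mathbf 1_E(Z)$ and $u'(Z')=\sqrt{\mu(Z')}\,\mathbf 1_{E'}(Z')$. Taking the geometric mean of the two bounds,
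\begin{equation}\label{eq:Gupper}
\mu(\cG)\leq\frac{p^\theta}{n_p}\sum_{\tau\in\cT(v,\{p\})}\ \sum_{Z\in\Fl_L}u(Z)u'(\tau Z).
\end{equation}

The right-hand side is controlled by a Hecke operator. Let $F'$ be the closed neighborhood of $F$ of radius ${\rm diam}\,F$, so that $\tau F\subset F'$ for all $\tau\in\cT(v,\{p\})$. Define functions on $\Gamma\bs(S\times\Fl_L)$ by
\[
U(x,Z)=\sum_{\gamma\in\Gamma}\mathbf 1_F(\gamma x)u(\gamma Z),\qquad U'(x,Z)=\sum_{\gamma\in\Gamma}\mathbf 1_{F'}(\gamma x)u'(\gamma Z).
\]
Unfolding, we see that for the appropriate sign
\[
\frac1{n_p}\sum_\tau\sum_Zu(Z)u'(\tau Z)\leq|\Fl_L|\,\langle T_p^\pm U',U\rangle.
\]
The translates of $F'$ have bounded overlap, and $u,u'$ have $\ell^2$-norm at most $1$. Hence $\|U\|_2$ and $\|U'\|_2$ are $O(|\Fl_L|^{-1/2})$, while $\int U\ll|E|^{1/2}/|\Fl_L|$ and $\int U'\ll|E'|^{1/2}/|\Fl_L|$. Inserting \eqref{eq:gap} and \eqref{eq:E} in \eqref{eq:Gupper}, and recalling that $A\leq p\leq P$, we find
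\[
\mu(\cG)\ll_\delta p^\theta\big(p^{-1/4}+P^{-\delta^2/10^4}\big)=o(1).
\]
This contradicts \eqref{eq:Glower} when $A$ is large. \qed

\appendix

\section{Configurations of primes}\label{app:levels}

We prove Proposition \ref{prop:levels}.

\subsection{Levels with many prime factors}
Let $p_1<\dots<p_n$ be the prime factors of $N$, and put $x_i=\log p_i$ and $B=A+1$. We may assume that $n\geq 4B\log_2\log N$ and that $n$ is large in terms of $A$. Choose $i$ maximizing $i/B-\log_2x_i$. Comparing with the indices $i-j$ and $n$ gives
\[
x_{i-j}\geq 2^{-j/B}x_i\quad(0\leq j<i),\qquad i-B\log_2x_i\geq\tfrac34n.
\]
In particular $i\geq n/2$, and so $l=\lfloor\log_2x_i\rfloor-1$ is at least $1$.

Divide the indices in $(i-Bl,i]$ into $l$ consecutive blocks of length $B$. They all exceed $\frac34n\geq A$. Let $q_j$ be the smallest prime of the $j$-th block, and let $\cP$ consist of the other primes of all the blocks. Then $\log q_j\geq 2^{-(l-j+1)}x_i\geq 2^j$, and $\log p\leq x_i<2^{l+2}$ for $p\in\cP$. Each block contributes to $\cP$ exactly $A$ primes larger than its $q_j$. We have thus found a $(2,A)$-configuration.

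\subsection{Almost all levels}
The levels have positive density among the integers. By a diagonal argument, it is enough to show for fixed $A$ that the integers containing a $(3,A)$-configuration have natural density one. Divisibility by finitely many primes is modeled exactly, in natural density, by selecting each prime $p$ independently with probability $1/p$. So we must show that the selected primes almost surely contain a $(3,A)$-configuration.

Fix $j_0\geq 1$ with $3^{j_0}\geq\log A$. For $j\geq j_0$, let $n_j$ be the number of selected primes of \emph{scale} $j$, by which we mean that $3^j\leq\log p<3^{j+1}$. Put $n_j=0$ for $j<j_0$. The $n_j$ are independent and have bounded fourth moments. By Mertens' theorem, they converge in law to a Poisson variable of mean $\log 3>1$.

Put $S_l=\sum_{j\leq l}n_j-l$, so that $S_0=0$, and call $l\geq 1$ a \emph{record} if $S_l\geq S_{l'}$ for all $0\leq l'<l$. By the strong law of large numbers, almost surely, for all large $X$,
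\[
S_X\gg X,\qquad \sum_{l\leq X}n_l^2\ll X,\qquad\sum_{l\leq X}\sum_{j\leq l}n_j3^{j-l}\ll X,
\]
with absolute implied constants. The running maximum of $S_l$ increases only at a record $l$, and then by at most $n_l$. The Cauchy--Schwarz inequality shows that there are $\gg X$ records up to $X$. So there is an absolute constant $C$ such that, almost surely, infinitely many records $l$ satisfy $\sum_{j\leq l}n_j3^{j-l}\leq C$.

Whether $l$ is such a record depends only on $n_1,\dots,n_l$. The probability that $n_{l+1}\geq CA$ is bounded below for large $l$. By the conditional Borel--Cantelli lemma, almost surely one of these records satisfies $n_{l+1}\geq CA$.

Fix such an $l$. Since it is a record, for each $1\leq j\leq l$ at least $l-j+1$ selected primes have scale in $[j,l]$. Let $q_l>\dots>q_1$ be the $l$ largest selected primes of scale at most $l$. Then $\log q_j\geq 3^j$ and $\sum_j\log q_j\leq C\,3^{l+1}$. Together with the set $\cP$ of selected primes of scale $l+1$, they form a $(3,A)$-configuration. \qed

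\section{Expansion of non-concentrated measures}\label{app:BG}

The following lemma is the argument of Bourgain and Gamburd \cite{BG}, stated for arbitrary measures. We use two results about $G=\PSL_d(\F_p)$, with $\ell^2$-norms taken for the counting measure.
\begin{itemize}
\item The weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao15}. Let $\nu$ be a symmetric probability measure and $K\geq 2$. Then either $\|\nu*\nu\|_2\leq\|\nu\|_2/K$, or there are a $K^{C}$-approximate subgroup $\mathscr A$ and $g\in G$ with $|\mathscr A|\leq K^{C}\|\nu\|_2^{-2}$ and $\nu(g\mathscr A)\geq K^{-C}$. Here $C$ is absolute.
\item The product theorem \cite{PS} (see also \cite{BGT}). There is $c_d>0$ such that every generating set $\mathscr A$ of $G$ satisfies $\mathscr A^3=G$ or $|\mathscr A^3|\geq|\mathscr A|^{1+c_d}$.
\end{itemize}

\begin{lemma}\label{lem:BG}
For every $c>0$ there is $\kappa>0$ such that the following holds for all large $p$. Let $\nu$ be a measure of mass at most $1$ on a coset of $G$ in $\PGL_d(\F_p)$. Suppose that $\nu(gH)\leq p^{-c}$ for all $g$ and all proper subgroups $H$ of $G$. Then $\nu$ has norm at most $p^{-\kappa}$ on the functions of mean zero on $\Fl_p$.
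\end{lemma}

\begin{proof}
After a left translation, $\nu$ is supported on $G$. A non-trivial representation of $G$ has dimension at least $(p-1)/2$, so a proper subgroup has at least this index. The uniform measure on $G$ annihilates the functions of mean zero on $\Fl_p$. Adding a multiple of it and decreasing $c$, we may assume that $\nu$ has mass $1$.

Put $\nu_0=\check\nu*\nu$ and $\nu_{j+1}=\nu_j*\nu_j$. These measures are symmetric and satisfy $\nu_j(gH)\leq p^{-c}$. Apply the first result above to $\nu_j$ with $K=p^{\kappa_1}$, where $\kappa_1$ is small in terms of $c$ and $d$. Since $|G|^{-1}\leq\|\nu_j\|_2^2\leq 1$, its second alternative holds for some $j\leq d^2/\kappa_1$.

The bound on cosets shows that $\mathscr A$ generates $G$ and that $|\mathscr A|\geq p^cK^{-C}$. As $|\mathscr A^3|\leq K^{2C}|\mathscr A|$, the product theorem forces $\mathscr A^3=G$. Therefore $\|\nu_j\|_2^2\leq K^{3C}/|G|\leq p^{1/2}/|G|$.

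Let $\lambda$ be an eigenvalue of $\nu_0$ in a non-trivial irreducible representation. It occurs at least $(p-1)/2$ times in the regular representation, where $\nu_j*\nu_j$ has trace $|G|\,\|\nu_j\|_2^2$. Hence $\frac12(p-1)\lambda^{2^{j+1}}\leq p^{1/2}$. Since $G$ is transitive on $\Fl_p$, the lemma follows.
\end{proof}

\begin{thebibliography}{BMMP}

\bibitem[ABL]{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem[AL]{AL} N. Anantharaman and E. Le Masson, \emph{Quantum ergodicity on large regular graphs}, Duke Math. J. \textbf{164} (2015).

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. \textbf{167} (2008).

\bibitem[Bre]{Bre} E. Breuillard, \emph{Approximate subgroups and super-strong approximation}, arXiv:1407.3158.

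\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[BL]{BL} S. Brooks and E. Lindenstrauss, \emph{Non-localization of eigenfunctions on large regular graphs}, Israel J. Math. \textbf{193} (2013).

\bibitem[BMMP]{BMMP} F. Brumley, S. Marshall, J. Matz and C. Peterson, \emph{Quantum ergodicity in the Benjamini--Schramm limit for locally symmetric spaces}, arXiv:2604.01075.

\bibitem[BM]{BM} F. Brumley and J. Matz, \emph{Quantum ergodicity for compact quotients of $\SL_d(\R)/\SO(d)$ in the Benjamini--Schramm limit}, arXiv:2009.05979.

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem[Hel]{Hel} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Hos]{Host} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995).

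\bibitem[Hu]{Hu} Y. Hu, \emph{Triple product formula and mass equidistribution on modular curves of level $N$}, arXiv:1409.8173.

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. \textbf{114} (2002).

\bibitem[LS]{LS} E. Le Masson and T. Sahlsten, \emph{Quantum ergodicity and Benjamini--Schramm convergence of hyperbolic surfaces}, Duke Math. J. \textbf{166} (2017); arXiv:1605.05720.

\bibitem[Lin]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006).

\bibitem[Ne1]{Nel11} P. Nelson, \emph{Equidistribution of cusp forms in the level aspect}, Duke Math. J. \textbf{160} (2011).

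\bibitem[Ne2]{Nel18} P. Nelson, \emph{Microlocal lifts and quantum unique ergodicity on $\GL_2(\Q_p)$}, Algebra Number Theory \textbf{12} (2018).

\bibitem[NPS]{NPS} P. Nelson, A. Pitale and A. Saha, \emph{Bounds for Rankin--Selberg integrals and quantum unique ergodicity for powerful levels}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Nor]{Nori} M. Nori, \emph{On subgroups of $\GL_n(\F_p)$}, Invent. Math. \textbf{88} (1987).

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

\bibitem[PS]{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Rei]{Reiner} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[Rud]{Rud} D. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

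\bibitem[SV]{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem[Ta1]{Tao15} T. Tao, \emph{Expansion in finite simple groups of Lie type}, Grad. Stud. Math. 164, Amer. Math. Soc., 2015.

\bibitem[Ta2]{Tao16} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem[Tho]{Thomas} J. Thomas, \emph{Delocalisation of eigenfunctions on large genus random surfaces}, arXiv:2002.01403.

\end{thebibliography}

\end{document}
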